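\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newenvironment{enui}{\begin{enumerate}[(i)]}{\end{enumerate}}
\newenvironment{enua}{\begin{enumerate}[(a)]}{\end{enumerate}}

\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\CP{\mathbb{CP}}
\newcommand\Ham{\operatorname{Ham}}
\newcommand\PSS{\operatorname{PSS}}
\newcommand\ev{\operatorname{ev}}
\newcommand\om{\omega}
\newcommand\Om{\Omega}
\newcommand\La{\Lambda}
\newcommand\Si{\Sigma}
\newcommand\ga{\gamma}
\newcommand\dd{\partial}
\newcommand\x{\times}
\newcommand\sub{\subseteq}
\newcommand\LL{\mathcal L}
\newcommand\HH{\mathcal H}
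\newcommand\KK{\mathcal K}
\newcommand\VV{\mathcal V}
\newcommand\MM{\mathcal M}
\newcommand\PP{\mathcal P}
\newcommand\CC{\mathcal C}
\newcommand\NN{\mathcal N}

\title[Kirwan surjectivity for the Hamiltonian group]{Kirwan Surjectivity for the Hamiltonian Group: Loop Rotation and Splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a Hamiltonian action of a compact group on a closed symplectic manifold $(M,\om)$. By Kirwan's theorem every rational cohomology class of $M$ has an equivariant extension. The c-splitting conjecture of Lalonde and McDuff asserts the same for the full group $\Ham(M,\om)$. Equivalently, the rational cohomology of every Hamiltonian fibration should be the tensor product of the cohomologies of its base and its fiber.

We prove this conjecture, over all bases, if $M$ is symplectically aspherical, or monotone, or has first Chern class vanishing on spheres. For arbitrary $M$ we prove it over all bases with vanishing second Betti number.

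Both proofs count holomorphic sections equivariantly with respect to rotations of the domain. The topological input is Goodwillie's theorem on the free loop space.
\end{abstract}

\maketitle
\tableofcontents

\section{Main result}\label{sec:main}

Let $(M,\om)$ be a closed connected symplectic manifold of dimension $2m$, and let $G:=\Ham(M,\om)$. Homology and cohomology are rational unless other coefficients are indicated. A \emph{Hamiltonian fibration} is a fiber bundle $P\to B$ over a connected CW complex, with fiber $M$ and structure group $G$. It is called \emph{c-split} iff the restriction map
\[H^*(P)\to H^*(M)\]
is surjective. By the Leray--Hirsch theorem, $H^*(P)$ is then isomorphic to $H^*(B)\otimes H^*(M)$ as a module over $H^*(B)$.

Suppose that a compact connected Lie group $K$ acts on a symplectic manifold $V$ with proper moment map, freely on the zero level. Kirwan \cite{Ki} showed that the natural map from $H_K^*(V)$ to the cohomology of the symplectic quotient is surjective. This is the map that Ziltener \cite{Zi} proposed to deform, following ideas of Salamon, by counting vortices. If $K$ acts on $M$ in a Hamiltonian way and $V=M\x T^*K$, then the quotient is $M$ and the Kirwan map is the restriction
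\begin{equation}\label{eq:kappa}\kappa:H_K^*(M)\to H^*(M).\end{equation}
In this instance Kirwan's theorem says that fibrations with structure group $K$ are c-split. The map (\ref{eq:kappa}) makes sense for every group that acts on $M$. The universal case $K=G$ is the subject of the following conjecture, which originates in \cite{LM}.

\begin{conj}[Lalonde--McDuff] Every Hamiltonian fibration is c-split.
\end{conj}

Kirwan's proof is based on Morse theory for the moment map, which is not available for $G$. We use holomorphic sections instead. The first result needs the following condition.

\medskip
\noindent{\bf Hypothesis (H):} \emph{Every class $A\in\pi_2(M)$ with $\om(A)>0$ satisfies $c_1(A)\geq0$.}
\medskip

This holds if $(M,\om)$ is symplectically aspherical, if it is monotone, and if $c_1$ vanishes on $\pi_2(M)$.

\begin{thm}[Splitting over arbitrary bases]\label{thm:main} If (H) holds, then every Hamiltonian fibration with fiber $(M,\om)$ is c-split.
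\end{thm}

The second result makes no assumption on $M$.

\begin{thm}[Splitting for arbitrary fibers]\label{thm:all} Let $P\to B$ be a Hamiltonian fibration whose classifying map induces the zero map $H_2(B)\to H_2(BG)$. Then $P$ is c-split. In particular, every Hamiltonian fibration over a base with $H_2(B;\Q)=0$ is c-split.
\end{thm}

Since $H_2(BG;\Z)=\pi_1(G)$, we obtain the following extension of Kirwan's theorem.

\begin{cor}[Kirwan surjectivity]\label{cor:Kirwan} Assume that (H) holds or that $\pi_1(G)$ is a torsion group. Let $K$ be a topological group that acts on $M$ through a continuous homomorphism to $G$, for example $K=G$. Then the map (\ref{eq:kappa}) is surjective, and $H_K^*(M)$ is a free module over $H^*(BK)$.
\end{cor}

These results do not settle the conjecture completely. They leave open the case in which (H) fails and the classifying map is non-zero on $H_2$. What is missing for this case is explained at the end of Section \ref{sec:proof main}.

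The idea of the proof of Theorem \ref{thm:main} is as follows. We may assume that the base is a finite simply connected complex $X$. To a loop in $X$ we attach the Floer homology of the holonomy of $P$ along it. Floer's equation does not require a base point on the circle. These groups therefore form a local system $\HH$ on the Borel construction $\LL$ for the rotation action on the free loop space of $X$. Floer theory in families yields a spectral sequence that starts with $H_*(\LL;\HH)$.

Suppose that a non-zero class in $H_*(M)$ bounds in $P$. Its product with $\CP^n$ then defines a class supported on the constant loops, which is hit by a differential whose order is bounded independently of $n$. On the other hand, by Goodwillie's theorem, $\LL$ has the homology of $\CP^\infty$, up to torsion for the equivariant parameter. This leaves nothing that could hit the class if $n$ is large.

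There is an obstacle to this argument. The group $\pi_1(\LL)=\pi_2(X)$ acts on $\HH$ by Seidel's representation, and Goodwillie's theorem fails for coefficients in a non-trivial character. We remove the obstacle by twisting the Floer complex with the inverse of an eigenvalue of this action. The twist does not affect the constant loops.

The proof of Theorem \ref{thm:all} uses only closed curves. A splitting can be transported from one section of a sphere bundle to another. The new point is that families of spheres through a fixed point detect the entire homology of a 2-connected space. This is again a consequence of Goodwillie's theorem.

\subsection*{Related work and remarks}
Apart from the case of a compact structure group, the conjecture was known for fibers with the hard Lefschetz property, by an argument of Blanchard \cite{Bl}. Building on \cite{LMP,Mc}, Lalonde and McDuff \cite{LM} proved it for arbitrary fibers over certain bases. These include spheres, coadjoint orbits, products of complex projective spaces, and complexes of dimension at most three. Abouzaid, McLean and Smith \cite{AMS} obtained a splitting with integer coefficients over $S^2$. Bai, Pomerleano and Xu \cite{BPX} treated enumeratively rationally connected bases. We know of no earlier proof of Theorem \ref{thm:main} even for $B=T^4$.

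Several ideas below are due to others. The spectral sequence of a family of Floer homologies is due to Hutchings \cite{Hu}. The view of the Floer complex as a local system over the free loop space of a classifying space comes from Teleman's work on gauge theory, see \cite{Te} and \cite[Section 2]{PT}. Savelyev \cite{Sav} counted holomorphic sections over families of Hamiltonian loops. Goodwillie's theorem was applied to localized equivariant symplectic homology in \cite{ACF,Zh}. The transport of a splitting along spheres, and Lemma \ref{le:surj}, are taken from \cite{LM}. Our contribution is to combine loop rotation with these tools to obtain the splitting, and to deal with the Seidel monodromy.

The equation for holomorphic sections used here is the first of the two vortex equations, with $G$ as the gauge group. The compactification in \cite{Zi} sets aside the rotational symmetry of the domain. In the present argument this symmetry is essential.

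\subsection*{Organization}
Section \ref{sec:loop} is topological. It extends Goodwillie's theorem to local coefficients and deduces a non-vanishing criterion for spectral sequences (Proposition \ref{prop:surv}). In Section \ref{sec:Floer} we construct the Floer complex of a family of circles (Proposition \ref{prop:complex}). Theorems \ref{thm:main} and \ref{thm:all} are proved in Sections \ref{sec:proof main} and \ref{sec:proof all}. The appendix contains three topological lemmas.

\section{Loop rotation and local coefficients}\label{sec:loop}

Let $X$ be a simply connected space with base point $x_0$. The circle acts on the free loop space $LX$ by rotation. We denote
\[\LL:=(LX\x ES^1)/S^1.\]
The constant loops form a subspace $X\x\CP^\infty\sub\LL$. We write
\[j:\CP^\infty=\{x_0\}\x\CP^\infty\to\LL\]
for the inclusion. Let $u\in H^2(\LL)$ be the Euler class of the circle bundle $LX\x ES^1\to\LL$, and let $U$ be the cap product with $u$. We orient $\CP^n$ in such a way that $U[\CP^n]=[\CP^{n-1}]$.

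\begin{thm}[Goodwillie {\cite[Section V.3]{Go}}]\label{thm:Good} Assume that $X$ is simply connected, is homotopy equivalent to a CW complex, and has finitely generated integral homology in each degree. Then
\[j^*:H^*(\LL)[u^{-1}]\to\Q[u,u^{-1}]\]
is an isomorphism.
\end{thm}

(See also \cite{VB} for a proof based on minimal models.) For the rest of this section $X$ is a finite simply connected CW complex, and $\La$ is an algebraically closed field of characteristic zero. The group
\[\pi:=\pi_1(\LL)\cong\pi_1(LX)\cong\pi_1(\Om X)\cong\pi_2(X)\]
is finitely generated and abelian. Hence a local system $\VV$ of finite dimensional $\La$-vector spaces on $\LL$ is the direct sum of its generalized eigenspaces $\VV_\chi$, indexed by characters $\chi:\pi\to\La^\x$. We call $\VV$ \emph{unipotent} iff only the trivial character occurs. For $h$ in the fiber $\VV_0$ over the base point, we denote by $h^{\rm un}$ the component that belongs to the trivial character. We define
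\[b_n(h):=j_*\big([\CP^n]\otimes h\big)\in H_{2n}(\LL;\VV),\qquad B_i:=j_*H_i(\CP^\infty;\VV_0).\]
Thus $Ub_n(h)=b_{n-1}(h)$, $B_{2n}=b_n(\VV_0)$, and $B_i=0$ for odd $i$.

\begin{prop}[Uniform localization]\label{prop:loc} For every $\ell$ there exist positive integers $e(i)$, $i\geq0$, depending only on $X$ and $\ell$, such that the following holds for every local system $\VV$ of rank at most $\ell$.
\begin{enui}
\item\label{loc:image} We have $U^{e(i)}H_{i+2e(i)}(\LL;\VV)\sub B_i$.
\item\label{loc:inj} If $b_{e(1)}(h)=0$, then $h^{\rm un}=0$.
\end{enui}
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:loc}]\setcounter{claim}{0}
\begin{claim}\label{claim:char} If $\chi$ is a non-trivial character, then $H_*(\LL;\chi)=0$.
\end{claim}
\begin{proof}[Proof of Claim \ref{claim:char}] Since $\Om X$ is a connected $H$-space, $\pi$ acts trivially on the homology of its universal cover $\widetilde{\Om X}$. We choose $g\in\pi$ with $\chi(g)\neq1$. It acts on the groups
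\[H_*\big(\pi;H_*(\widetilde{\Om X})\otimes\chi\big)\]
by a scalar different from 1. It also acts trivially, because it is central. Hence these groups vanish, and so does $H_*(\Om X;\chi)$. The claim now follows from the Serre spectral sequences of the fibrations $\Om X\to LX\to X$ and $LX\to\LL\to\CP^\infty$.
\end{proof}

Each $\VV_\chi$ is an iterated extension of copies of $\chi$. By Claim \ref{claim:char} only the unipotent summand of $\VV$ contributes to $H_*(\LL;\VV)$. We may therefore assume that $\VV$ is unipotent. We abbreviate $R_i(\VV):=H_i(\LL,\CP^\infty;\VV)$.

\begin{claim}\label{claim:tors} There are numbers $e_\ell(i)$ such that $U^{e_\ell(i)}$ vanishes on $R_{i+2e_\ell(i)}(\VV)$, for every unipotent $\VV$ of rank at most $\ell$.
\end{claim}
\begin{proof}[Proof of Claim \ref{claim:tors}] By Theorem \ref{thm:Good} every element of $H^i(\LL,\CP^\infty)$ is annihilated by a power of $u$. This space has finite dimension, so a single power $u^{e_1(i)}$ annihilates it. Dualizing proves the claim for $\ell=1$.

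For $\ell>1$ we choose an exact sequence $0\to\VV'\to\VV\to\La\to0$ and set
\[e':=e_{\ell-1}(i),\qquad e'':=e_1(i+2e').\]
Let $c\in R_{i+2e'+2e''}(\VV)$. Then $U^{e''}c$ maps to zero in $R_{i+2e'}(\La)$. It therefore comes from $R_{i+2e'}(\VV')$, and is annihilated by $U^{e'}$. Hence $e_\ell(i):=e'+e''$ has the required property.
\end{proof}

We set $e:=e_\ell$. Statement (\ref{loc:image}) follows from Claim \ref{claim:tors} and the exact sequence of the pair $(\LL,\CP^\infty)$. To prove (\ref{loc:inj}), let $n:=e(1)$ and assume that $b_n(h)=0$. Then $[\CP^n]\otimes h$ is the boundary of some $c\in R_{2n+1}(\VV)$. It follows that $h\in H_0(\CP^\infty;\VV_0)=\VV_0$ is the boundary of $U^nc=0$. This proves Proposition \ref{prop:loc}.
\end{proof}

The next result is the form in which we use Goodwillie's theorem in the proof of Theorem \ref{thm:main}. It is important that $n$ does not depend on the complex or on the local system.

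\begin{prop}[Survival]\label{prop:surv} For all $\ell,r\geq1$ there exists $n=n(X,\ell,r)$ with the following property. Let $\VV$ be a local system on $\LL$ of rank at most $\ell$. Let $(C,\dd)$ be a differential $\La$-vector space with a finite increasing filtration, and let $(E^k_i,d^k)$ be its spectral sequence. Let $U:C\to C$ be a chain map that lowers the filtration by two. Assume that in the range $i\leq2n+r$,
\begin{enua}
\item there are isomorphisms $E^2_i\cong H_i(\LL;\VV)$ that intertwine the two operators $U$, and
\item every element of $B_i$ is a permanent cycle.
\end{enua}
If $h\in\VV_0$ satisfies $h^{\rm un}\neq0$, then $b_n(h)$ is non-zero in $E^{r+1}_{2n}$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:surv}] With $e$ as in Proposition \ref{prop:loc}, we define
\[n_2:=e(1),\qquad n_{k+1}:=n_k+e(2n_k+k),\qquad n:=n_{r+1}.\]
We show by induction that $b_{n_k}(h)$ is non-zero in $E^k$, for $2\leq k\leq r+1$. The case $k=2$ is Proposition \ref{prop:loc}(\ref{loc:inj}).

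Let $k\leq r$, $i:=2n_k+k$, and $e:=e(i)$. Suppose that $b_{n_{k+1}}(h)$ vanishes in $E^{k+1}$. Then in $E^k$ it equals $d^kc$, for some $c\in E^k_{i+2e}$. Note that $i+2e=2n_{k+1}+k\leq2n+r$. By Proposition \ref{prop:loc}(\ref{loc:image}) the class $U^ec\in E^k_i$ is represented by an element of $B_i$. It is therefore a permanent cycle, and in $E^k$ we obtain
\[b_{n_k}(h)=U^eb_{n_{k+1}}(h)=U^ed^kc=d^kU^ec=0.\]
This contradicts the induction hypothesis and proves Proposition \ref{prop:surv}.
\end{proof}

\section{Floer homology for families of circles}\label{sec:Floer}

In this section we assume (H). The main result, Proposition \ref{prop:complex}, provides a complex to which Proposition \ref{prop:surv} can be applied. We take $\La$ to be the Novikov field of formal sums $\sum a_iT^{\lambda_i}$ with $a_i\in\C$, $\lambda_i\in\R$, and $\lambda_i\to\infty$. It is algebraically closed. Hamiltonian fibrations over manifolds are taken to be smooth.

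\subsection{A single circle}
A \emph{datum} on a Hamiltonian fibration $Q$ consists of a Hamiltonian connection and a smooth family $J$ of $\om$-compatible almost complex structures on the fibers. We denote by $\Om$ the coupling form of the connection. This is the unique closed two-form on $Q$ that restricts to $\om$ on the fibers, makes the horizontal spaces orthogonal to the fibers, and for which $\Om^{m+1}$ has fiber integral zero. It is natural under pullback.

Let the base of $Q$ be a Riemann surface. A section $v$ is \emph{holomorphic} iff the vertical part $\nabla v$ of its derivative is complex linear. Its energy then satisfies
\begin{equation}\label{eq:energy}\frac12\int|\nabla v|^2=\int v^*\Om-\int v^*\Om^{\rm hor},\end{equation}
where $\Om^{\rm hor}$ is the horizontal part of $\Om$, which is given by the curvature. We count $v$ with the \emph{weight} $T^{\int v^*\Om}$. By a \emph{sphere} we mean a non-constant $J$-holomorphic sphere in a fiber. By (H) the Chern number of every sphere is non-negative, for every $J$.

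A \emph{circle} is a free and transitive $S^1$-space $S$. No base point is chosen. Let $Q\to S$ be a Hamiltonian fibration with a datum. A \emph{generator} is a horizontal section that is contractible in some trivialization of $Q$. It is then contractible in every trivialization, because the orbits of a Hamiltonian loop are contractible \cite[Section 9.1]{MS}. We call the datum \emph{regular} iff the following conditions hold.
\begin{itemize}
\item The holonomy is non-degenerate, and the holomorphic sections over $\R\x S$ that connect generators are regular.
\item The simple spheres form a regular family over $S$.
\item No generator meets a sphere of Chern number at most one. No connecting section of index at most two meets a sphere of Chern number zero.
\end{itemize}
After trivializing $Q$, this is the usual setting of Hamiltonian Floer theory. We use the following results from \cite{Fl,HS,PSS,Se}. (See also \cite{Sa} and \cite[Chapter 12]{MS}, and \cite{FH} for orientations.)

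\begin{thm}[Floer homology]\label{thm:Floer} Assume (H).
\begin{enui}
\item Regular data exist. For a regular datum, the weighted count of connecting sections of index one is a differential on the $\La$-vector space $CF(Q)$ spanned by the generators. We denote its homology by $HF(Q)$.
\item\label{Floer:cont} For a Hamiltonian fibration over a cylinder, with regular data at the ends, the weighted count of rigid holomorphic sections induces an isomorphism between the Floer homologies of the ends. This \emph{continuation map} is invariant under deformations relative to the ends and is compatible with concatenation.
\item\label{Floer:PSS} Consider a Hamiltonian fibration over a plane with a cylindrical end $Q\to S$, and identify the fiber over the center with $M$. Let $N\to M$ be a map from a closed oriented manifold. The weighted count of rigid holomorphic sections that meet $N$ at the center defines a class that depends only on $[N]\in H_*(M)$. The resulting map
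\[\PSS:H_*(M;\La)\to HF(Q)\]
is an isomorphism. It is invariant under deformations and compatible with continuation maps.
\end{enui}
\end{thm}

\subsection{The moduli spaces of a family}
Let $W$ be a compact connected manifold, possibly with boundary. Let $Z\to W$ be a principal $S^1$-bundle and $Q\to Z$ a Hamiltonian fibration. A path in $W$ sweeps out a cylinder in $Z$. Hence by Theorem \ref{thm:Floer}(\ref{Floer:cont}) the spaces $HF(Q|Z_w)$, $w\in W$, form a local system $\HH$ on $W$. By Theorem \ref{thm:Floer}(\ref{Floer:PSS}) its rank is $\dim H_*(M)$.

We choose a Morse function on $W$ with a Morse--Smale negative gradient flow that points inwards along $\dd W$ and is standard in Morse charts. For a critical point $p$ we denote by $|p|$ its index, and by $W^u(p)$ and $W^s(p)$ its unstable and stable manifolds. We choose disjoint small closed balls $O_p$ around the critical points. Let $D\sub W$ be the zero set of a section of $Z\x_{S^1}\C$ that is transverse to zero. We may assume that $D$ avoids the balls and is transverse to all the manifolds $W^u(p)\cap W^s(q)$.

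Over $O_p$ we identify $Z$ with $O_p\x Z_p$ and $Q$ with $O_p\x(Q|Z_p)$. We pull back a regular datum from $Q|Z_p$. We extend these choices to a principal connection $\alpha$ on $Z$ and a datum on $Q$.

Let $\ga:\R\to W$ be a flow line. Parallel transport for $\alpha$ identifies $\ga^*Z$ with the cylinder $\R\x Z_{\ga(0)}$. We denote this Riemann surface by $\Si_\ga$ and pull $Q$ and its datum back to it. Wherever $\ga$ lies in $O_p$, the equation for holomorphic sections over $\Si_\ga$ is Floer's equation for the datum at $p$.

\begin{defi}\label{defi:cap} A \emph{capped family} consists of
\begin{itemize}
\item a compact oriented manifold $Y$ and a smooth map $w:Y\to W\setminus\dd W$, such that $w$ and $w|\dd Y$ are transverse to all stable manifolds,
\item an extension $\widehat Q$ of the pullback of $Q$ from the circle bundle $w^*Z$ to the associated disk bundle, and
\item a section $\sigma$ of $\widehat Q$ along the centers of the disks.
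\end{itemize}
We call it \emph{split} iff $Y=N\x Y'$ with $N$ and $Y'$ closed, $w$ and $\widehat Q$ are pulled back from $Y'$, the fibration $\widehat Q$ is trivialized along the centers over $Y'$, and $\sigma$ is given by a map $N\to M$.
\end{defi}

For $\eta\in Y$ we attach to the disk over $\eta$ the half-cylinder over the forward flow line of $w(\eta)$. This gives a plane $\Si_\eta$. We extend the datum from the half-cylinders to the disks, smoothly in $\eta$. On a split family we use an extension that is pulled back from $Y'$.

Let $x$ and $y$ be generators over critical points $p$ and $q$. We consider three moduli spaces.
\begin{enua}
\item\label{mod:a} $\MM(x,y)$ consists of the pairs $(\ga,v)$, modulo translation, where $\ga$ is a flow line from $p$ to $q$ and $v$ is a holomorphic section over $\Si_\ga$ running from $x$ to $y$. Translation invariant pairs are called \emph{stationary} and are excluded.
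\item\label{mod:b} $\MM_D(x,y)$ consists of such pairs with $\ga(0)\in D$. Here we do not divide by translations.
\item\label{mod:c} $\MM_Y(y)$ consists of the pairs $(\eta,v)$, where $w(\eta)\in W^s(q)$, and $v$ is a holomorphic section over $\Si_\eta$ that is asymptotic to $y$ and takes the value $\sigma(\eta)$ at the center.
\end{enua}
In case (\ref{mod:a}) with $p=q$ these are the moduli spaces of Theorem \ref{thm:Floer}. In all other cases the domain varies in a \emph{parameter manifold} $\PP$, whose dimension is
\begin{equation}\label{eq:dim}|p|-|q|-1,\qquad|p|-|q|-2,\qquad\dim Y-|q|,\end{equation}
respectively. The expected dimension is $\dim\PP$ plus the Fredholm index of $v$, minus $2m$ in case (\ref{mod:c}).

\begin{prop}[Regularity and compactness]\label{prop:cpt} Fix finitely many capped families, each of which is split or has split boundary. For generic data the following holds.
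\begin{enui}
\item The moduli spaces (\ref{mod:a})--(\ref{mod:c}) are manifolds of the expected dimension.
\item For every $\lambda$, their zero-dimensional parts contain only finitely many points with $\int v^*\Om\leq\lambda$.
\item Their one-dimensional parts with $\int v^*\Om\leq\lambda$ have compactifications that are manifolds with boundary. The boundary points are the pairs of rigid solutions that meet at a generator and, in case (\ref{mod:c}), the rigid elements of $\MM_{\dd Y}(y)$.
\end{enui}
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:cpt}] For a family with boundary, each choice below is made first over the boundary and then extended.

{\bf Spheres.} Let $\CC\to\PP$ be the family of domains over a parameter manifold. We choose $J$ such that the simple spheres in the fibers over $\CC$ form a regular family. Over a ball $O_p$ this holds already, since there $\CC$ submerses onto the circle $Z_p$. Elsewhere $J$ may be varied freely, and the condition holds generically. The simple spheres of Chern number zero then sweep out the image of a manifold of dimension $\dim\CC+2m-4$. This has codimension four in the total space of the fibration over $\CC$.

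In case (\ref{mod:c}) we also arrange that the simple chains of spheres which lie over the center of $\Si_\eta$ and start at $\sigma(\eta)$ form a regular family. These are the standard transversality results for simple stable maps, with parameters \cite[Chapters 3 and 6]{MS}. For a split family it suffices to vary $J$ over $Y'$, since the universal evaluation map at the start of a chain is a submersion, and hence transverse to $N\to M$.

{\bf Sections.} We now fix $J$. Except over a constant flow line in case (\ref{mod:a}), the domain contains an open set on which the connection can be varied freely. In case (\ref{mod:c}) this is the open disk. In the other cases it is an embedded piece of $\Si_\ga$ that lies outside the balls $O_p$. There we replace $\Om$ by $\Om+d(H\alpha)$, where $H$ is a function on $Q$ with fiberwise mean zero and support away from the balls.

The resulting variation of the equation can take any value at a given point of the open set. An element of the cokernel of the linearized operator that annihilates all these variations therefore vanishes on an open set. By unique continuation it vanishes identically. The same argument applies if the variations of $v$ are required to vanish at finitely many given points. Thus the universal space of solutions is a manifold, and evaluation at distinct points of the domain is a submersion onto the fibers. This remains true for a split family, because the argument is carried out for a fixed domain.

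By the Sard--Smale theorem, for generic connections the moduli spaces are regular. Moreover, they are transverse to the spheres of Chern number zero and to the endpoints of the above chains. This proves (i).

{\bf Compactness.} The curvature term in (\ref{eq:energy}) vanishes wherever the flow line lies in one of the balls $O_p$. The time that a flow line spends outside these balls is uniformly bounded, and the disks form a compact family. Hence a bound on $\int v^*\Om$ gives a bound on the energy.

Consider a sequence with such a bound, in a moduli space of dimension $d\leq1$. By Gromov--Floer compactness a subsequence converges to a broken solution with trees of spheres attached. Let $k$ be the number of non-stationary pieces of the broken solution, and let $c$ be the total Chern number of the spheres. By (H) every sphere contributes a non-negative amount to $c$. We show that there are no spheres.

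Suppose first that no tree is attached at the center of a plane. If $k=0$, then $d=2c-1$, and a generator meets a sphere of Chern number at most one. This is excluded by regularity of the datum at the critical point. If $k\geq1$, then the dimensions of the moduli spaces containing the non-stationary pieces add up to
\begin{equation}\label{eq:count}d-2c-(k-1).\end{equation}
Hence $c=0$. If there were any spheres, some piece would meet a simple sphere of Chern number zero. For a cylinder over a constant flow line, this is excluded by regularity of the datum at the critical point. For any other piece, such configurations form a manifold of dimension at most $d+2-4<0$.

Suppose now that a tree is attached at the center of a plane. If the plane still satisfies its constraint at the center, the preceding argument applies. Otherwise the tree contains a chain that connects $\sigma(\eta)$ to $v(0)$. We discard all other spheres and replace the chain by an underlying simple chain, with $t\geq1$ components. By (H) its Chern number $c'$ is at most $c$. For a fixed parameter, simple chains with two free endpoints have expected dimension $2m+2c'-2t$. Imposing the two incidence conditions, we find that the configuration has total dimension
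\[d-2(c-c')-2t-(k-1)<0.\]
This is impossible.

Thus there are no spheres. By (\ref{eq:count}) we have $k=1$ if $d=0$, and $k\leq2$ if $d=1$. In case (\ref{mod:b}) the marked point stays on a non-stationary piece, since $D$ avoids the balls. This proves (ii) and the compactness assertion in (iii).

{\bf Gluing.} Along a neck near a critical point $p$, the equation is the translation invariant Floer equation at $p$. Hence a pair of rigid solutions is glued by the standard construction for continuation maps with parameters \cite[Sections 3.3 and 3.4]{Sa}. If both flow lines are non-constant, the length of the neck is the time that the glued flow line spends in $O_p$. (Compare \cite{Hu} and \cite[Section 2]{BO}.) This proves (iii) and Proposition \ref{prop:cpt}.
\end{proof}

\subsection{The complex}
Let $\KK$ be a local system of one-dimensional $\La$-vector spaces on $W$. We denote by $o_p$ the orientation line of $W^u(p)$ and define
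\[C:=\bigoplus_pCF(Q|Z_p)\otimes o_p\otimes\KK_p.\]
We filter $C$ by the subspaces $F_i$ spanned by the summands with $|p|\leq i$.

The moduli spaces are oriented by the orientations of the parameter manifolds and the gluing isomorphisms of determinant lines \cite{FH}. These isomorphisms do not involve base points on the circles. We count a rigid solution with its sign, its weight, and the parallel transport of $\KK$ along its flow line. The counts for (\ref{mod:a}) and (\ref{mod:b}) define maps
\[\dd,\,U:C\to C.\]
Given a capped family $Y$ and a flat trivialization of $w^*\KK$, the count for (\ref{mod:c}) defines an element $\Phi(Y)\in C$. The sums converge in $\La$. This follows from Proposition \ref{prop:cpt} and the fact that the flow lines in question lie in finitely many homotopy classes.

\begin{prop}[The complex of a family]\label{prop:complex} The following statements hold.
\begin{enui}
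\item\label{cx:ss} $(C,\dd)$ is a filtered complex, and $U$ is a chain map with $UF_i\sub F_{i-2}$. The spectral sequence satisfies
\[E^2_i=H_i(W;\HH\otimes\KK),\]
and on this page $U$ is the cap product with the Euler class of $Z$.
\item\label{cx:bdry} We have $\Phi(Y)\in F_{\dim Y}$ and $\dd\Phi(Y)=\pm\Phi(\dd Y)$.
\item\label{cx:split} Let $Y=N\x Y'$ be split, with $w^*\KK$ trivialized over $Y'$, and let $k:=\dim Y'$. Then $\Phi(Y)$ is a cycle in $F_k$. Its class in $E^2_k$ is
\[\pm w_*\big([Y']\otimes\PSS[N]\big).\]
\end{enui}
\end{prop}

To make sense of the last formula, note that each disk over $Y'$ has a map $\PSS$. By Theorem \ref{thm:Floer}(\ref{Floer:PSS}) these maps form an isomorphism from the constant local system $H_*(M;\La)$ on $Y'$ to $w^*\HH\cong w^*(\HH\otimes\KK)$.

\begin{proof}[Proof of Proposition \ref{prop:complex}] Weights and parallel transport are multiplicative under breaking, and they are constant on each component of a moduli space. Counting the boundary points of the one-dimensional spaces (\ref{mod:a}), (\ref{mod:b}) and (\ref{mod:c}) therefore gives
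\[\dd^2=0,\qquad\dd U=U\dd,\qquad\dd\Phi(Y)=\pm\Phi(\dd Y),\]
respectively. The assertions about the filtration hold because a parameter manifold is empty if the corresponding number in (\ref{eq:dim}) is negative. This proves (\ref{cx:bdry}).

The part of $\dd$ that preserves $|p|$ is the Floer differential over the critical points. Hence
\[E^1_i=\bigoplus_{|p|=i}\HH_p\otimes o_p\otimes\KK_p.\]
The part that lowers $|p|$ by one is a sum over isolated flow lines. Each of them contributes its continuation map, which is the parallel transport of $\HH$, tensored with that of $\KK$. Thus $(E^1,d^1)$ is the Morse complex of $W$ with coefficients in $\HH\otimes\KK$.

In the same way, the part of $U$ that lowers $|p|$ by exactly two is the sum of the parallel transports along the flow lines through the isolated points of $D\cap W^u(p)\cap W^s(q)$. This is the Morse-theoretic cap product with the class dual to $D$. This proves (\ref{cx:ss}).

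In the situation of (\ref{cx:split}), the map $Y'\to W$ is transverse to the stable manifolds. It therefore misses $W^s(q)$ if $|q|>k$, and hence $\Phi(Y)\in F_k$. If $|q|=k$, then finitely many points $\eta\in Y'$ are mapped to $W^s(q)$. By Theorem \ref{thm:Floer}(\ref{Floer:PSS}), each of them contributes to $E^1_k$ the class $\PSS[N]$ at $\eta$, transported along the flow line to $q$, with the sign of the intersection. The sum of these contributions is the Morse cycle that represents $w_*([Y']\otimes\PSS[N])$. This proves Proposition \ref{prop:complex}.
\end{proof}

\section{Proof of Theorem \ref{thm:main} (Splitting over arbitrary bases)}\label{sec:proof main}

We argue by contradiction. A failure of the splitting produces a capped family whose boundary is split. By Proposition \ref{prop:complex} the class of this boundary dies on a fixed page of the spectral sequence. After a suitable twist, Proposition \ref{prop:surv} shows that it survives.

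\begin{proof}[Proof of Theorem \ref{thm:main}]\setcounter{claim}{0} Assume that some Hamiltonian fibration with fiber $M$ is not c-split. By Lemma \ref{le:bord} there exist a finite simply connected complex $X$, a Hamiltonian fibration $P\to X$, a compact oriented manifold $\widehat N$ with boundary $N$, and a map
\begin{equation}\label{eq:bord}(\widehat N,N)\to(P,M)\quad\textrm{such that}\quad[N]\neq0\textrm{ in }H_*(M).\end{equation}
Here $M$ is the fiber over $x_0$. We set
\[r:=\dim\widehat N,\qquad\ell:=\dim H_*(M),\qquad n:=n(X,\ell,r),\]
where $n$ is as in Proposition \ref{prop:surv}.

{\bf The family of circles.} By Lemma \ref{le:approx} the inclusion $X\x\CP^{n+r}\to\LL$ factors, up to homotopy, through a $(2n+r+2)$-connected map $g:W\to\LL$, where $W$ is a compact manifold with boundary. Let $Z\to W$ be the pullback of the circle bundle $LX\x ES^1\to\LL$. Let $Q\to Z$ be the pullback of $P$ under the composition
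\[Z\to LX\x ES^1\to X,\]
where the second map evaluates a loop at $1\in S^1$.

Section \ref{sec:Floer} provides a local system $\HH$ of rank $\ell$ on $W$. Since $g$ induces an isomorphism on fundamental groups, local systems on $W$ and on $\LL$ are the same thing. For every such system, $g$ induces an isomorphism on homology in degrees at most $2n+r$.

{\bf The capped families.} On the circle over a constant loop $x$, the evaluation map is constant. Hence over $X\x\CP^{n+r}$ the fibration $Q$ extends to the disk bundle, and the fiber over the center of a disk is $P_x$. This gives the following capped families.
\begin{itemize}
\item We choose finitely many maps $N_a\to M$ from closed oriented manifolds whose classes span $H_*(M)$. For $k\leq n+r$ the product $N_a\x\CP^k$ is a split capped family, lying over $\{x_0\}\x\CP^k$.
\item The product $\widehat N\x\CP^n$ is a capped family, lying over $X\x\CP^n$. Its map to $X$ and its section along the centers are given by (\ref{eq:bord}). Its boundary is the split family $N\x\CP^n$.
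\end{itemize}
We achieve the transversality required in Definition \ref{defi:cap} by homotopies, first on $\CP^{n+r}$ and its subspaces $\CP^k$, and then on $\widehat N\x\CP^n$ relative to the boundary. We fix data for these families as in Proposition \ref{prop:cpt}.

{\bf The twist.} Let $\HH_0$ be the fiber of $\HH$ over the base point, and let
\[h:=\PSS[N]\in\HH_0.\]
By (\ref{eq:bord}) and Theorem \ref{thm:Floer}(\ref{Floer:PSS}) we have $h\neq0$. Hence there exists a character $\chi$ of $\pi_1(\LL)$ such that the component of $h$ in $\HH_\chi$ is non-zero. We define $\KK$ to be the local system with monodromy $\chi^{-1}$, and set $\VV:=\HH\otimes\KK$.

The space $X\x\CP^{n+r}$ is simply connected. We may therefore trivialize $\KK$ over it. This trivializes $\KK$ over all of our capped families, compatibly with passing to the boundary. It also identifies $\VV_0$ with $\HH_0$. By the choice of $\chi$,
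\begin{equation}\label{eq:hun}h^{\rm un}\neq0\quad\textrm{in }\VV_0.\end{equation}
Let $(C,\dd,U)$ be the complex of Proposition \ref{prop:complex} for this $\KK$.

\begin{claim}\label{claim:hyp} The hypotheses of Proposition \ref{prop:surv} are satisfied.
\end{claim}
\begin{proof}[Proof of Claim \ref{claim:hyp}] Hypothesis (a) follows from Proposition \ref{prop:complex}(\ref{cx:ss}) and the connectivity of $g$. To check (b), let $2k\leq2n+r$. By Proposition \ref{prop:complex}(\ref{cx:split}) the class $b_k(\PSS[N_a])\in E^2_{2k}$ is represented by the cycle $\pm\Phi(N_a\x\CP^k)$. It is therefore a permanent cycle. Since $\PSS$ is surjective, these classes span $B_{2k}$.
\end{proof}

By Claim \ref{claim:hyp}, (\ref{eq:hun}) and Proposition \ref{prop:surv}, the class $b_n(h)$ is non-zero in $E^{r+1}_{2n}$.

On the other hand, by Proposition \ref{prop:complex}(\ref{cx:split}) this class is represented by $\pm\Phi(N\x\CP^n)\in F_{2n}$. By Proposition \ref{prop:complex}(\ref{cx:bdry}) we have
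\[\Phi(N\x\CP^n)=\pm\dd\Phi(\widehat N\x\CP^n),\qquad\Phi(\widehat N\x\CP^n)\in F_{2n+r}.\]
Hence $b_n(h)$ vanishes in $E^{r+1}_{2n}$. This contradiction proves Theorem \ref{thm:main}.
\end{proof}

\noindent{\bf Remark.} Hypothesis (H) entered only through Theorem \ref{thm:Floer} and Proposition \ref{prop:cpt}. Semipositivity would not suffice for the proof of the latter, since $\dim W$ is large and spheres of negative Chern number can occur in large families. The argument of this section would prove the full conjecture, given virtual counts for the spaces (\ref{mod:a})--(\ref{mod:c}) that satisfy Theorem \ref{thm:Floer} and Proposition \ref{prop:complex}. We expect that such counts exist, but we do not construct them here. $\Box$

\section{Proof of Theorem \ref{thm:all} (Splitting for arbitrary fibers)}\label{sec:proof all}

In this section we do not assume (H). The only analytic input is the existence of parametrized Gromov--Witten classes of closed curves.

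\begin{thm}[Parametrized Gromov--Witten classes]\label{thm:GW} Let $E\to B$ be a smooth fiber bundle with closed fiber $F$ over a closed connected oriented manifold. Assume that $E$ carries a closed two-form that is symplectic on each fiber. Let $A\in H_2(F;\Z)$ be invariant under monodromy. Then there exists a class in $H^*(E\x_BE)$ whose restriction to $F\x F$ is Poincar\'e dual to the Gromov--Witten class
\[\ev_*\big[\overline{\MM}_{0,2}(F,A)\big]^{\rm vir}.\]
\end{thm}

The class is Poincar\'e dual to the image of the virtual class of the space of fiberwise stable maps. The assertion about its restriction is the naturality of this class under pullback to a point of $B$. See L\^e and Ono \cite{LO}. These classes are also the main tool in \cite{LM,BPX}. We will use as well that the Gromov--Witten classes of $F$ are invariant under deformation of the symplectic form.

For a space $X$ with base point $x_0$, we consider the space $\operatorname{Map}_*(S^2,X)$ of maps that send $\infty$ to $x_0$. The circle acts on it by rotating $S^2=\C\cup\{\infty\}$. We denote by $\NN$ the Borel construction of this action. Evaluation at $0$ is invariant and defines a map
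\[\ev_0:\NN\to X.\]

\begin{prop}[Spheres detect homology]\label{prop:detect} If $X$ is a finite 2-connected complex, then $\ev_0$ induces a surjection $H_*(\NN)\to H_*(X)$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:detect}] The map $\ev_0$ is a fibration. A map $S^2\to X$ that sends both poles to $x_0$ is the same thing as a free loop in $\Om X$. Under this identification, rotation of the sphere becomes rotation of the loop. Hence the fiber of $\ev_0$ is $L(\Om X)\x_{S^1}ES^1$.

The space $\Om X$ is simply connected and satisfies the hypotheses of Theorem \ref{thm:Good}. Thus the map $\NN\to X\x\CP^\infty$ of fibrations over $X$ induces an isomorphism on the cohomology of the fibers after inverting $u$. Localization is exact, and the Serre spectral sequences have finitely many columns. It follows that
\[H^*(X)[u,u^{-1}]\to H^*(\NN)[u^{-1}]\]
is an isomorphism. Therefore $\ev_0^*:H^*(X)\to H^*(\NN)$ is injective. This proves Proposition \ref{prop:detect}.
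\end{proof}

\begin{prop}[Transport along spheres]\label{prop:transport} Let $X$ be a 2-connected complex and $P\to X$ a Hamiltonian fibration. Let $B$ be a closed connected oriented manifold and $f:B\to\NN$ a map. Then $(\ev_0\circ f)^*P$ is c-split.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:transport}] The map $f$ determines an $S^2$-bundle $\CC\to B$ with structure group $S^1$ and sections $s_0$ and $s_\infty$. It also determines a map $\CC\to X$, which restricts to $\ev_0\circ f$ on $s_0$ and to the constant $x_0$ on $s_\infty$. Let $E\to\CC$ be the pullback of $P$. Then
\[P_0:=s_0^*E=(\ev_0\circ f)^*P,\qquad s_\infty^*E=B\x M.\]
We choose a coupling form $\Om$ on $E\to\CC$, and a closed two-form $\tau$ on $\CC$ that is positive on the fibers of $\CC\to B$. For large $c$ the form $\Om+c\tau$ is symplectic on the fibers of $E\to B$.

Since $\pi_2(X)=0$, such a fiber $F$ is a trivial Hamiltonian fibration $S^2\x M$. We deform its connection to the trivial one. If $c$ is large, this deforms the symplectic form on $F$ to a product form, and it shows that $\Om|F$ is cohomologous to $\om$. We may therefore compute the Gromov--Witten classes of $F$ with a product almost complex structure.

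Let $A:=[S^2\x\{\rm pt\}]$. Consider a stable map to $F$ whose class has the same pairings with $\Om$ and $\tau$ as $A$. Its projection to $M$ has zero area and is therefore constant. Its projection to $S^2$ has degree one. Hence its class is $A$.

The space of such maps with two marked points is $S^2\x S^2\x M$, and it is unobstructed. So the Gromov--Witten class of $A$ is Poincar\'e dual to the pullback of the diagonal class $\Delta\in H^*(M\x M)$ to $F\x F$. In particular it is non-zero. The monodromy of $E\to B$ preserves the Gromov--Witten classes and the cohomology classes of $\Om$ and $\tau$. It therefore fixes $A$.

We take the class provided by Theorem \ref{thm:GW} and restrict it to
\[s_0^*E\x_Bs_\infty^*E=P_0\x M.\]
This gives a class in $H^*(P_0\x M)$ whose restriction to $M\x M$ is $\Delta$. Its slant products with a basis of $H_*(M)$ are classes on $P_0$ that restrict to a basis of $H^*(M)$. This proves Proposition \ref{prop:transport}.
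\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}] A fibration is c-split iff $H_*(M)\to H_*(P)$ is injective. Since homology has compact supports, this may be checked over finite subcomplexes of the base.

{\bf Assume first that the base is 2-connected.} We replace it by a CW complex whose 2-skeleton is a point, and pass to a finite subcomplex $X$. By Proposition \ref{prop:detect} and Thom's theorem, there are finitely many maps $f_a:B_a\to\NN$ from closed connected oriented manifolds, such that the classes $(\ev_0\circ f_a)_*[B_a]$ span $H_*(X)$. By Proposition \ref{prop:transport} the pullback of $P$ to each $B_a$ is c-split. Hence $P$ is c-split, by Lemma \ref{le:surj}.

{\bf Consider now the general case.} We may assume that $B$ is finite. As $BG$ is simply connected, the classifying map factors through a finite simply connected complex $X_0$. After enlarging $X_0$, we may assume that $H_2(B)\to H_2(X_0)$ is zero. We denote the Hamiltonian fibration over $X_0$ and its pullbacks by $P$.

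Let $\Gamma:=\pi_2(X_0)$. The composition
\[B\to X_0\to K(\Gamma,2)\]
is a class in $H^2(B;\Gamma)$ that vanishes rationally. It is therefore annihilated by some integer $k\geq1$. Let $K'$ be the homotopy fiber of multiplication by $k$ on $K(\Gamma,2)$, and let $X_1$ be the homotopy pullback of $X_0$ under $K'\to K(\Gamma,2)$. Then the map $B\to X_0$ lifts to $X_1$. So it suffices to show that $P|X_1$ is c-split.

The space $K'$ is a connected loop space with finite homotopy groups, and hence has the rational homology of a point. The homotopy fiber of $P|X_1\to K'$ is $P|X_2$, where $X_2$ is the 2-connected cover of $X_0$. This fibration is pulled back from the simply connected space $K(\Gamma,2)$. The Serre spectral sequence therefore shows that
\[H_*(P|X_2)\to H_*(P|X_1)\]
is an isomorphism. By the first case, $H_*(M)$ injects into the left-hand side. Hence it injects into the right-hand side. This proves Theorem \ref{thm:all}.
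\end{proof}

\noindent{\bf Remark.} Proposition \ref{prop:detect} fails for spaces that are only simply connected. For example, no $S^2$-bundle over a surface maps with non-zero degree to a K3 surface, since its second Betti number is too small. This is the reason why the proof of Theorem \ref{thm:main} uses Floer homology instead of closed spheres. $\Box$

\appendix
\section{Auxiliary results}

The first two lemmas were used in the proof of Theorem \ref{thm:main}.

\begin{lemma}[Null-bordism]\label{le:bord} Assume that some Hamiltonian fibration with fiber $M$ is not c-split. Then there exist a finite simply connected complex $X$, a Hamiltonian fibration $P\to X$, a compact oriented manifold $\widehat N$ with boundary $N$, and a map as in (\ref{eq:bord}).
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:bord}] The universal fibration over $BG$ is not c-split either. Hence some non-zero homogeneous class in $H_*(M)$ vanishes in its total space. Since $G$ is connected, we may replace $BG$ by a CW complex whose 1-skeleton is a point. The class then vanishes in the total space $P$ over some finite subcomplex $X$, and $X$ is simply connected.

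Rational framed bordism is naturally isomorphic to rational homology. Therefore a non-zero multiple of the class is represented by a framed manifold $N\to M$ that bounds in $P$.
\end{proof}

\begin{lemma}[Finite approximation]\label{le:approx} Let $X$ be a finite simply connected complex. For all $n$ and $k$, the inclusion $X\x\CP^n\to\LL$ factors, up to homotopy, through a $k$-connected map $W\to\LL$, where $W$ is a compact connected manifold with boundary.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:approx}] By Serre's finiteness theorem the homotopy groups of $X$, and hence those of $\LL$, are finitely generated. So are the homology groups of the universal cover of $\LL$. Moreover, the group $\pi=\pi_1(\LL)$ is abelian, so that the ring $\Z[\pi]$ is Noetherian.

We attach finitely many cells to $X\x\CP^n$ to obtain a map to $\LL$ that is an isomorphism on $\pi_1$. From then on, the first non-vanishing relative homotopy group is a relative homology group of the universal covers. It is therefore finitely generated over $\Z[\pi]$, and can be killed by attaching finitely many cells. (This is the argument of Wall \cite{Wa}.) We obtain a $k$-connected map from a finite complex. We take $W$ to be a regular neighborhood, in a Euclidean space, of a homotopy equivalent simplicial complex.
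\end{proof}

The last lemma was used in the proof of Theorem \ref{thm:all}. It is the surjection lemma of \cite{LM}.

\begin{lemma}[Descent of the splitting]\label{le:surj} Let $P\to X$ be a Hamiltonian fibration, and let $B_a\to X$ be finitely many maps such that $\bigoplus_aH_*(B_a)\to H_*(X)$ is surjective. If the pullback of $P$ to each $B_a$ is c-split, then so is $P$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:surj}] We show by induction that all differentials in the cohomological Serre spectral sequence of $P$ vanish. If those preceding $d_k$ vanish, then $E_k=H^*(X)\otimes H^*(M)$. This injects into the direct sum of the corresponding pages for the pullbacks, on which $d_k$ is zero. Hence $d_k=0$.
\end{proof}

\end{document}
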